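\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\eps{\varepsilon}
\def\ffi{\varphi}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\dd{\,\mathrm{d}}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Rearrangement of sets and Fourier norms]{On the rearrangement problem of Hardy and Littlewood for exponents $p\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by Jaming's comparison of a Fourier transform with that of the symmetric rearrangement, we study the sharp form of this comparison for sets. We prove that, for every real $p\geq4$ and every $N$, arithmetic progressions are the only sets of $N$ integers whose exponential sum has maximal $L^p$ norm. The inequality was classical for even integers $p$.

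As a consequence, intervals are the only subsets of the line of given measure that maximize the $L^p$ norm of the Fourier transform. This answers a question of Christ in dimension one for all $p\geq4$. The range $2<p<4$ is left open.
\end{abstract}

\maketitle

\section{Introduction}

Rearrangement increases convolution integrals, and therefore increases those norms of a Fourier transform that can be written as convolution integrals. For a finite set $A\subset\Z$, put
$$
P_A(z)=\sum_{n\in A}z^n,\qquad \|P_A\|_p^p=\frac1{2\pi}\int_0^{2\pi}|P_A(e^{it})|^p\dd t,
$$
and let $[N]=\{0,\dots,N-1\}$. One of the earliest results of this kind is the following (see also \cite[Chapter X]{HLP}).

\begin{theorem}[Hardy--Littlewood, Gabriel \cite{Ga}]\label{th:gab}
If $p$ is a positive even integer and $A\subset\Z$ has $N$ elements, then $\|P_A\|_p\leq\|P_{[N]}\|_p$.
\end{theorem}

The question of what happens for other exponents goes back to Hardy and Littlewood \cite{HL}. For $p=1$ the expected inequality is the reverse one. This is the strong Littlewood conjecture, recently proved by Alsalem \cite{Al1,Al2}. For $p>2$ not even, the convolution structure is lost, and so are several of its consequences. The rearrangement inequality for general coefficients can fail (Lehmer \cite{Le}), and changing signs in $P_A$ can increase the norm (Mockenhaupt and Schlag \cite{MS}). What survives in general is a comparison up to a constant. It follows from the local $L^2$ estimates of Montgomery \cite{Mo} for series and of Jaming \cite{Ja} for integrals. For sets, H\"older's inequality and Theorem \ref{th:gab} give a constant close to $1$, but larger than $1$.

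We show that the constant is exactly $1$ for all $p\geq4$. Let
$$
c_p=\int_\R\Bigl|\frac{\sin\pi\xi}{\pi\xi}\Bigr|^p\dd\xi .
$$

\begin{theorem}\label{th:main}
Let $p\geq4$ be real, and let $A\subset\Z$ be a set of $N$ elements which is not an arithmetic progression. Then
$$
\|P_A\|_p^p<c_pN^{p-1}\leq\|P_{[N]}\|_p^p .
$$
If $N\geq4$, then more precisely $\|P_A\|_p^p\leq\bigl(1-\frac3{2N^2}\bigr)c_pN^{p-1}$.
\end{theorem}

The continuous problem was posed by Christ \cite{Ch}, who asked whether ellipsoids maximize $\|\widehat{\chi_E}\|_p$ among sets $E\subset\R^d$ of given measure. He proved this for $p$ in unspecified neighbourhoods of $4,6,8,\dots$, and he proved local maximality for large $p$. Maldague \cite{Ma} extended the first of these results to functions dominated by $\chi_E$. On the line we obtain the whole range $p\geq 4$.

\begin{theorem}\label{th:line}
Let $p\geq4$, let $E\subset\R$ have finite positive measure, and let $E^*$ be the centered interval of the same measure. Then
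$$
\|\widehat{\chi_E}\|_p^p\leq\|\widehat{\chi_{E^*}}\|_p^p=c_p|E|^{p-1}.
$$
Equality holds only if $E$ is an interval up to a null set.
\end{theorem}

We take two devices from \cite{Ja}. The first is to write a Fourier norm as a convolution form and to rearrange its kernel. Applied to the autocorrelation of $A$, this identifies the \emph{second best} set for even exponents, and the resulting gap settles the case of small sets. The second is to compare integrals of oscillating functions against a decreasing weight through the layer cake representation. This will handle unions of two progressions.

These two cases are joined by an induction in which $A$ is split into its even and odd elements. That idea is due to Alsalem \cite[Section 3]{Al2}, who combined it with a computer search for $p=1$. The inequalities that drive the induction are different here, and the only numerical work is the evaluation of a few explicit expressions.

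\medskip

Section 2 collects notation and estimates for Dirichlet kernels. Section 3 deals with the second best set, and Section 4 with the splitting. Theorem \ref{th:main} is proved in Section 5 and Theorem \ref{th:line} in Section 6. We end with comments on the missing exponents.

\section{Preliminaries and notation}

\subsection{Generalities}
Unless otherwise stated, $p\geq4$. A \emph{progression} is a finite arithmetic progression. For a set $A$ of $N$ integers we put
$$
I_p(A)=N^{1-p}\|P_A\|_p^p=\frac{2N}\pi\int_0^{\pi/2}\Bigl|\frac{P_A(e^{2i\theta})}N\Bigr|^p\dd\theta,
\qquad
\eps_p(A)=N^2\Bigl(\frac{I_p(A)}{c_p}-1\Bigr).
$$
We call $\eps_p(A)$ the \emph{excess} of $A$. Both quantities are invariant under translations, reflections and dilations of $A$, and $I_2(A)=1$. On the line, $\widehat\ffi(\xi)=\int\ffi(x)e^{-2i\pi x\xi}\dd x$.

\subsection{The sinc function and Dirichlet kernels}
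Let $\sinc x=\sin x/x$ and $c_p^0=\frac2\pi\int_0^\pi(\sinc x)^p\dd x$. We use the classical values
$$
c_2=1,\qquad c_4=\tfrac23,\qquad c_6=\tfrac{11}{20},\qquad c_2^0=0.9028\dots
$$
Since $|\sinc|\leq0.22$ on $[\pi,\infty)$, we have $0\leq c_p-c_p^0\leq0.098\cdot0.22^{p-2}$ for $p\geq2$. The expansion
\begin{equation}\label{eq:log}
-\log\sinc x=\sum_{k\geq1}\frac{\zeta(2k)}k\Bigl(\frac x\pi\Bigr)^{2k},\qquad|x|<\pi,
\end{equation}
shows that $\sinc(y/\sqrt p)^p$ increases with $p$ to $e^{-y^2/6}$ (for $|y|<\pi\sqrt p$). This Gaussian comparison is familiar from Ball's integral inequality \cite{Ba}. Hence $\sqrt p\,c_p^0$ increases to $\sqrt{6/\pi}<1.382$, and
\begin{equation}\label{eq:cp}
1.32\leq\sqrt p\,c_p\leq1.392\quad(p\geq4),\qquad \sqrt p\,c_p\geq1.346\quad(p\geq6).
\end{equation}
For $0<\rho\leq1/2$, the functions $\sqrt p\,\rho^p$ and $(p-2)\sqrt p\,\rho^p$ decrease on $[4,\infty)$. Therefore
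\begin{equation}\label{eq:geo}
\rho^{p-4}\leq\frac{c_p}{0.66},\qquad(p-2)\rho^{p-4}\leq\frac{2c_p}{0.66}.
\end{equation}

\begin{lemma}\label{lem:beta}
For every $\Lambda>0$,
$$
\frac{2p}\pi\int_0^{1.93/\sqrt\Lambda}\theta^2\Bigl(1-\frac{\Lambda\theta^2}6\Bigr)^p\dd\theta\geq1.94\,c_p\Lambda^{-3/2}.
$$
\end{lemma}

\begin{proof}
The left side equals $\frac2\pi p^{-1/2}\Lambda^{-3/2}\int_0^{1.93\sqrt p}y^2(1-\frac{y^2}{6p})^p\dd y$. This integral increases with $p$ and equals $4.267\dots$ for $p=4$. We conclude with \eqref{eq:cp}.
\end{proof}

Let $\delta_n(\theta)=\dfrac{\sin n\theta}{n\sin\theta}$, so that $|P_{[n]}(e^{2i\theta})|=n|\delta_n(\theta)|$. For $n\geq2$,
\begin{equation}\label{eq:delta}
1-\frac{(n^2-1)\theta^2}6\leq\delta_n(\theta)\leq\sinc\bigl(\sqrt{n^2-1}\,\theta\bigr)\leq e^{-(n^2-1)\theta^2/6}.
\end{equation}
The first inequality holds for all $\theta$, because $\delta_n$ is the mean of the functions $\cos(n-1-2j)\theta$, $0\leq j<n$. The other two hold on $[0,\pi/n]$, by \eqref{eq:log} and $n^{2k}-1\geq(n^2-1)^k$.

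\begin{lemma}\label{lem:ap}
For $n\geq3$, let $J_n=[\min(\frac\pi n,\frac\pi4),\frac\pi2]$ and $T_n=\frac{2n}\pi\int_{J_n}\delta_n^2$. Then $\delta_n^2\leq1/8$ on $J_n$, and $T_n\leq0.098$. Moreover,
$$
0\leq\eps_p([n])\leq\tfrac58\qquad\text{for all }n\geq2 .
$$
\end{lemma}

\begin{proof}
For $k\in\Z$ put $\lambda_k=\sin^2\theta/(\theta+k\pi)^2$. It is classical that $\sum\lambda_k=1$ and $\sum\lambda_k^2=1-\frac23\sin^2\theta$. Periodizing $|\sinc n\theta|^p$ gives, for $p\geq2$,
$$
c_p=\frac{2n}\pi\int_0^{\pi/2}|\delta_n|^p\sum_k\lambda_k^{p/2}\dd\theta,
$$
and the part of this integral over $[\pi/n,\pi/2]$ is at most $c_p-c_p^0$. Thus $\eps_p([n])\geq0$. Taking $p=2$ shows that $T_n\leq0.098$ for $n\geq4$, while $T_3=\frac12-\frac4{3\pi}<0.076$. On $J_n$ we have $|\delta_3|\leq1/3$ and, for $n\geq4$, $|\delta_n|\leq(n\sin\frac\pi n)^{-1}\leq8^{-1/2}$.

For $p\geq4$, the inequalities of Jensen and Bernoulli give
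$$
\sum\lambda_k^{p/2}\geq\Bigl(\sum\lambda_k^2\Bigr)^{p/2-1}\geq1-\frac{p-2}3\sin^2\theta .
$$
We use this on $[\pi/n,\pi/2]$, together with $\delta_n^2\sin^2\theta\leq n^{-2}$, and we use \eqref{eq:delta} on $[0,\pi/n]$. With $T_2=0$, this yields
$$
I_p([n])\leq\frac{n\,c_p^0}{\sqrt{n^2-1}}+(c_p-c_p^0)+\frac{p-2}{3n^2}\,8^{-(p-4)/2}\,T_n .
$$
By \eqref{eq:geo}, $\eps_p([n])\leq n^2\bigl(n/\sqrt{n^2-1}-1\bigr)+1.011\,T_n$. The first term decreases with $n$, and is less than $0.619$, $0.546$, $0.525$ for $n=2,3,4$. The sum is thus always less than $5/8$.
\end{proof}

\subsection{Rearrangements}
Let $r\geq0$ be an even, finitely supported sequence on $\Z$ whose maximum is $r(0)$. Its symmetric decreasing rearrangement $r^*$ is the even sequence such that $r^*(0)=r(0)$ and $r^*(1)\geq r^*(2)\geq\cdots$ is a rearrangement of $(r(h))_{h\geq1}$. We need the discrete form of Riesz's inequality.

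\begin{lemma}[{Gabriel \cite{Ga}, \cite[Theorem 374]{HLP}}]\label{lem:riesz}
For such sequences $r_1,\dots,r_m$, one has $(r_1*\dots*r_m)(0)\leq(r_1^**\dots*r_m^*)(0)$.
\end{lemma}

The next lemma plays the part of the estimate on the waves of Bessel functions in \cite[Section 4]{Ja}.

\begin{lemma}\label{lem:waves}
Let $\psi$ be continuous, even, $\pi$-periodic and nondecreasing on $[0,\pi/2]$. Let $F\geq0$ be nonincreasing on $[0,\pi/9]$. Then, for $k\geq3$,
$$
\int_0^{\pi/9}F(\theta)\psi(k\theta)\dd\theta\geq\int_0^{\pi/9}F(\theta)\psi(3\theta)\dd\theta .
$$
\end{lemma}

\begin{proof}
By the layer cake representation we may take $F=\chi_{[0,T]}$. We then have to compare the means of $\psi$ over $[0,L]$ and $[0,L_0]$, where $L\geq L_0$ and $L_0\leq\pi/3$.

Fix $0<y<\pi/2$, and consider the proportion of those $t\in[0,L]$ for which $\dist(t,\pi\Z)\leq y$. If $L\leq\pi-y$, it is at most $y/L$. Beyond that point, its local maxima are attained at $L=j\pi+y$, $j\geq1$, and equal $(2j+1)y/(j\pi+y)\leq3y/\pi$. So it never exceeds $\min(1,y/L_0)$, which is the proportion for $[0,L_0]$. The lemma follows, since $\psi$ is a nondecreasing function of $\dist(t,\pi\Z)$.
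\end{proof}

\section{Gabriel's theorem and the second best set}

For $N\geq3$, we move one or both endpoints of an interval outwards by one step:
$$
B_N=\{0,1,\dots,N-2,N\},\qquad C_N=\{0,2,3,\dots,N-1,N+1\}.
$$

\begin{prop}\label{pro:second}
If $A$ has $N$ elements and is not a progression, then $I_{2m}(A)\leq I_{2m}(B_N)$ for every integer $m\geq2$.
\end{prop}

\begin{proof}
Write $A=\{a_1<\dots<a_N\}$, and let $r(h)$ be the number of pairs in $A$ with difference $h$. Then $\|P_A\|_{2m}^{2m}$ is the value at $0$ of the $m$-fold convolution of $r$. The corresponding sequence $r'$ for $B_N$ is symmetric decreasing:
$$
r'(1)=N-2,\qquad r'(h)=N-h\quad(2\leq h\leq N-1),\qquad r'(N)=1 .
$$
We claim that $\sum_{h=1}^kr^*(h)\leq\sum_{h=1}^kr'(h)$ for all $k$. For $k\geq N$ the right side is the total mass $N(N-1)/2$. So let $H$ be a set of $k\leq N-1$ positive integers. Then
$$
\sum_{h\in H}r(h)=\sum_{j=1}^N\#\{i<j:a_j-a_i\in H\}\leq\sum_{j=1}^N\min(k,j-1)=1+\sum_{h=1}^kr'(h).
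$$
Suppose that equality holds. Then all positive differences of $a_1,\dots,a_{k+1}$ lie in $H$, so $H=\{a_j-a_1:2\leq j\leq k+1\}$. The $k-1$ numbers $a_j-a_2$, $3\leq j\leq k+1$, lie in $H$ and are smaller than $\max H$. Hence $a_j-a_2=a_{j-1}-a_1$, and $a_1,\dots,a_{k+1}$ is a progression whose difference $d$ belongs to $H$. For $j>k+1$, equality forces $a_j-H\subset A$. Thus $a_j-d\in A$ for all $j\geq2$, and $A$ is a progression. This contradiction proves the claim.

By the layer cake representation, $\sum r^*K\leq\sum r'K$ for every symmetric decreasing $K\geq0$. Such sequences are stable under convolution. After applying Lemma \ref{lem:riesz}, we may therefore replace the $m$ factors $r^*$ by $r'$ one at a time.
\end{proof}

In the rest of this section we write $D=N\delta_N(\theta)$ and $\sigma=4\sin^2\theta$. A direct computation gives
\begin{equation}\label{eq:BC}
|P_{B_N}(e^{2i\theta})|^2=D^2+\sigma(1-D^2),\qquad|P_{C_N}(e^{2i\theta})|=|D(1-\sigma)|.
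\end{equation}
We also put $v=\delta_N^2$ and $u=N^{-2}|P_{B_N}(e^{2i\theta})|^2=v-\sigma(v-N^{-2})$. By \eqref{eq:BC}, $u\leq\max(v,4N^{-2})$.

\begin{coro}\label{cor:small}
Let $A$ have $N\leq8$ elements and not be a progression. Then $\eps_p(A)<0$, and $\eps_p(A)\leq-3/2$ if $N\geq4$.
\end{coro}

\begin{proof}
Put $g_m=\sqrt{2m}\,I_{2m}(B_N)$. Expanding the powers of $D^2-2\cos2\theta+2\cos2N\theta$, we find
$$
\|P_{B_N}\|_4^4=\frac{2N^3+N}3-4N+8,\qquad
\|P_{B_N}\|_6^6=\frac{11N^5+5N^3+4N}{20}-3N^3+21N-24 .
$$
For $m\geq4$ we use a pointwise bound. If $\theta\leq\pi/N$ and $u>4N^{-2}$, then $v>4N^{-2}$, and \eqref{eq:delta} gives
$$
u\leq v(1-3\sin^2\theta)\leq v\cos^6\theta\leq e^{-(N^2+8)\theta^2/3}.
$$
At all other points, $u\leq\max\bigl(4N^{-2},(N\sin\frac\pi N)^{-2}\bigr)\leq\tau:=\max(4N^{-2},\frac19)$. Since $I_2=1$, these points contribute at most $\tau^{m-1}$ to $I_{2m}$. Hence
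$$
g_m\leq1.382\,(1+8N^{-2})^{-1/2}+\sqrt8\,\tau^3\qquad(m\geq4).
$$
We obtain the following upper bounds.
$$
\begin{array}{c|cccccc}
N&3&4&5&6&7&8\\ \hline
\max(g_2,g_3)&1.112&1.125&1.168&1.204&1.231&1.253\\
\sup_{m\geq4}g_m&1.254&1.173&1.215&1.254&1.286&1.307
\end{array}
$$
Let $\gamma_3=1$, and $\gamma_N=1-\frac3{2N^2}$ for $N\geq4$. The entries of the first row are less than $1.305\gamma_N$, and those of the second are less than $1.339\gamma_N$.

Now write $p=2m+2t$ with $m\geq2$ and $0\leq t\leq1$. Hoeffding's lemma gives $p\leq(2m)^{1-t}(2m+2)^t\exp\bigl(\frac18\log^2(1+\frac1m)\bigr)$. By H\"older's inequality and Proposition \ref{pro:second},
$$
\sqrt p\,I_p(A)\leq\exp\bigl(\tfrac1{16}\log^2(1+\tfrac1m)\bigr)\max(g_m,g_{m+1}).
$$
The exponential is less than $1.0104$ for $m=2$ and less than $1.0052$ for $m\geq3$. So $\sqrt p\,I_p(A)$ is less than $1.32\gamma_N$ in the first case and less than $1.346\gamma_N$ in the second. By \eqref{eq:cp}, $I_p(A)<\gamma_Nc_p$.
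\end{proof}

For large $N$ the gap is too small to pay for H\"older's inequality, and we estimate $B_N$ and $C_N$ directly.

\begin{lemma}\label{lem:BC}
If $N\geq9$, then $\eps_p(B_N)\leq-3/2$ and $\eps_p(C_N)\leq-3/2$.
\end{lemma}

\begin{proof}
We compare both sets with $[N]$, whose excess is at most $5/8$. There is a gain near $\theta=0$ and a possible loss elsewhere. We use $\sigma/\cos2\theta\geq4\theta^2$ for $\theta<\pi/4$, and the midpoint inequality
\begin{equation}\label{eq:mid}
y^q-x^q\geq q(y-x)\Bigl(\frac{x+y}2\Bigr)^{q-1},\qquad0\leq x\leq y,\quad q\geq2 .
\end{equation}

\smallskip\noindent\emph{The set $B_N$.} Let $\Lambda=N^2+6$ and $\theta\leq1.93/\sqrt\Lambda$. Then $v\geq\sinc^2(1.93)>0.235$, so $v-u\geq0.947\sigma v$. Also $(u+v)/2\geq v\cos2\theta$, and $\sqrt{\cos2\theta}\geq1-\frac76\theta^2$ because $\theta<0.21$. By \eqref{eq:mid} and \eqref{eq:delta},
$$
v^{p/2}-u^{p/2}\geq0.947\,\frac p2\,\frac\sigma{\cos2\theta}\,(v\cos2\theta)^{p/2}\geq1.894\,p\,\theta^2\Bigl(1-\frac{\Lambda\theta^2}6\Bigr)^p .
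$$
By Lemma \ref{lem:beta}, this lowers the excess by at least $1.894\cdot1.94\,(81/87)^{3/2}>3.3$.

For the loss we use \eqref{eq:BC}. If $|D|\geq1$, then $|P_{B_N}|\leq|D|$. If $|D|<1$ and $\sigma\geq1$, then $|P_{B_N}|^2\leq\sigma$. If $\sigma\leq1$, then $|P_{B_N}|^p\leq(1-\sigma)|D|^p+\sigma$ by convexity. In all cases
$$
|P_{B_N}|^p-|D|^p\leq2^{p-4}\bigl(\sigma^2+\tfrac14\bigr).
$$
The mean of $\sigma^2$ is $6$. By \eqref{eq:geo}, the excess is raised by at most $6.25\,(2/N)^{p-4}/(Nc_p)<1.06$. Thus $\eps_p(B_N)\leq0.625-3.3+1.06<-3/2$.

\smallskip\noindent\emph{The set $C_N$.} Let $\Lambda=N^2+11$ and $\theta\leq1.93/\sqrt\Lambda$. Then $\sigma<1$, and
$$
\delta_N^p\bigl(1-(1-\sigma)^p\bigr)\geq\frac{p\sigma}{\cos2\theta}(\delta_N\cos2\theta)^p\geq4p\,\theta^2\Bigl(1-\frac{\Lambda\theta^2}6\Bigr)^p .
$$
The gain is at least $4\cdot1.94\,(81/92)^{3/2}>6.4$. A loss can occur only where $\sigma\geq1$. There $\sigma-1\leq3\sigma/4$, so $|P_{C_N}|\leq3|\sin\theta\sin N\theta|$. The mean of $\sin^4\theta\sin^4N\theta$ is $9/64$, so the loss is at most $\frac{729}{64}(3/N)^{p-4}/(Nc_p)<2$. Thus $\eps_p(C_N)<-3$.
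\end{proof}

\section{Splitting a set according to parity}

\subsection{The basic inequality}
We start with an inequality of Clarkson--Hanner type. Its coefficients do not depend on $p$, which lets us treat all exponents at once.

\begin{lemma}\label{lem:point}
Let $X,Y\in\C$, let $a,b\geq0$ with $a+b=1$, and let $d\geq1$ be an integer. Then
$$
\frac1{2d}\sum_{\omega^{2d}=1}|aX+\omega bY|^p\leq a^4|X|^p+b^4|Y|^p+\kappa\,a^2b^2|XY|^{p/2},
$$
where $\kappa=6$ if $d=1$ and $\kappa=4$ if $d\geq2$.
\end{lemma}

\begin{proof}
By continuity we may assume that $XY\neq0$. Call the right side $M$. On the $2d$-th roots of unity, with normalized counting measure, consider the functions
$$
g_\zeta(\omega)=a\sgn(X)|X|^{p\zeta/4}+\omega b\sgn(Y)|Y|^{p\zeta/4},\qquad0\leq\operatorname{Re}\zeta\leq1 .
$$
If $\operatorname{Re}\zeta=0$, then $\|g_\zeta\|_\infty\leq1$. If $\operatorname{Re}\zeta=1$, expanding the fourth power gives $\|g_\zeta\|_4^4\leq M$. The three lines theorem, used as in the proof of the Riesz--Thorin theorem, yields $\|g_{4/p}\|_p^p\leq M$.
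\end{proof}

Let $A$ have $N\geq9$ elements. After a dilation, we may assume that the differences of its elements have greatest common divisor $1$. Then
$$
P_A(z)=P_{A_0}(z^2)+zP_{A_1}(z^2)
$$
with nonempty sets $A_0,A_1$. After a translation, their sizes satisfy $n_0\geq n_1$. We set
$$
a=\frac{n_0}N,\quad b=\frac{n_1}N,\quad\Delta=n_0-n_1,\quad s=2\sqrt{ab}=\sqrt{1-\Delta^2/N^2}.
$$
Apply Lemma \ref{lem:point} with $d=1$, $X=P_{A_0}(z^2)/n_0$ and $Y=zP_{A_1}(z^2)/n_1$, and integrate over the circle. This gives
\begin{equation}\label{eq:rec0}
I_p(A)\leq a^3I_p(A_0)+b^3I_p(A_1)+\tfrac34\rho s^3\sqrt{I_p(A_0)I_p(A_1)},
\end{equation}
where $\rho=\int|XY|^{p/2}\big/\bigl(\int|X|^p\int|Y|^p\bigr)^{1/2}\leq1$. We bound $\rho$ by $1$ and the geometric mean by the arithmetic mean. In terms of the excess, the result is
\begin{equation}\label{eq:rec}
\eps_p(A)\leq-G+W_0\,\eps_p(A_0)+W_1\,\eps_p(A_1),
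\end{equation}
where
$$
G=3n_0n_1(1-s)=\frac{3\Delta^2s^2}{4(1+s)},\qquad W_0=a+\frac{6b^2}s\leq W_1=b+\frac{6a^2}s .
$$
Let $W=W_0+W_1=1+6/s-3s$, and let $R=\frac58W-G$. This is the value of the right side of \eqref{eq:rec} when both excesses equal $5/8$. From $\Delta/N\leq\Delta/9$, $G\geq\frac38\Delta^2s^2$ and $W_0\geq a+6b^2$, we get
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
\Delta&0&1&2&3\\ \hline
G\geq&0&0.37&1.42&3\\
W\leq&4&4.06&4.23&4.54\\
W_0\geq&2&1.74&1.51&1.33\\
R\leq&2.5&2.17&1.23&-0.16
\end{array}
\end{equation}

\subsection{Unions of two progressions}
When $A_0$ and $A_1$ are progressions of nearly the same size, \eqref{eq:rec} is not enough, and we have to recover part of what was lost in its proof.

\begin{prop}\label{pro:two}
In the above setting, assume that $\Delta\leq3$, that $A_0$ and $A_1$ are progressions, and that $A$ is not. Then $\eps_p(A)\leq-3/2$.
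\end{prop}

\begin{proof}
Note that $n_0\geq5$ and $n_1\geq3$. By Lemma \ref{lem:ap}, the right side of \eqref{eq:rec} is at most $R$.

Suppose that \eqref{eq:rec0} holds with $0.93$ in place of $\rho$. Since $I_p(A_j)\geq c_p$, we then have
$$
\eps_p(A)\leq R-\tfrac34\cdot0.07\,N^2s^3\leq R-4.25s^3 .
$$
By \eqref{eq:table}, this is less than $-3/2$. We check that this happens unless the differences $d_0,d_1$ of $A_0,A_1$ both equal $1$.

\smallskip\noindent\emph{Case 1: $d_0=d_1=d\geq2$.} The two parity classes of $A$ lie in two residue classes modulo $2d$. By our normalization, the difference of these classes is prime to $2d$. Replacing $z$ by $\omega z$ and averaging over $\omega^{2d}=1$, we may use Lemma \ref{lem:point} with $\kappa=4$. So \eqref{eq:rec0} holds with $2/3$ in place of $\rho$.

\smallskip\noindent\emph{Case 2: $d_0\neq d_1$.} Put $F_j=|\delta_{n_j}|^{p/2}$, a function on $\R/\pi\Z$. Then $\rho$ is the normalized scalar product of $F_0(d_0\theta)$ and $F_1(d_1\theta)$. To estimate it, we may assume that $d_0,d_1$ are coprime. One of them is at least $2$. The argument is symmetric, so say that it is $d=d_1$.

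Let $MF(\theta)=\frac1d\sum_{j=0}^{d-1}F(\theta+j\pi/d)$. Averaging over the translations by $j\pi/d$, which fix $F_1(d\theta)$, gives $\rho\leq\|MF_0\|_2/\|F_0\|_2$. If $F$ is supported in a half-open arc of length $\pi/2$, at most $\lceil d/2\rceil\leq2d/3$ terms of $MF$ are nonzero at each point. Then $\|MF\|_2\leq\sqrt{2/3}\,\|F\|_2$ by Cauchy--Schwarz.

We apply this to the restrictions $F'$ and $F''$ of $F_0$ to $[-\frac\pi4,\frac\pi4)$ and $[\frac\pi4,\frac{3\pi}4)$. By Lemma \ref{lem:ap} and \eqref{eq:geo},
$$
\frac{\|F''\|_2^2}{\|F_0\|_2^2}\leq\frac{0.098\cdot8^{-(p-2)/2}}{c_p}<0.137^2 .
$$
Hence $\rho\leq1.137\sqrt{2/3}<0.93$.

\smallskip\noindent\emph{Case 3: $d_0=d_1=1$.} Let $k\geq0$ be the distance between the centers of the two parity classes of $A$. It is an integer, and $k+\Delta$ is odd. With $X=\delta_{n_0}(\theta)$ and $Y=\delta_{n_1}(\theta)$, put
$$
Z_\pm=|aX\pm be^{i\phi}Y|,\qquad h(\theta,\phi)=\tfrac12(Z_+^p+Z_-^p).
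$$
Then $I_p(A)=\frac{2N}\pi\int_0^{\pi/2}h(\theta,k\theta)\dd\theta$, and $h(\theta,\phi)\leq h(\theta,0)$ by convexity.

If $\Delta=3$, the choice $k=0$ gives the set $C_N$, so $I_p(A)\leq I_p(C_N)$. The pairs $(\Delta,k)=(1,2)$ and $(2,1)$ give $B_N$, up to translation and reflection. All these sets are covered by Lemma \ref{lem:BC}. The pairs $(0,1)$ and $(1,0)$ give intervals, which are excluded. We may thus assume that $\Delta\leq2$ and $k\geq3$.

Let $w(\theta)=\bigl(1-(n_0^2-1)\theta^2/6\bigr)_+$. Where $w>0$, \eqref{eq:delta} gives $X,Y\geq w$. For $0\leq\phi\leq\pi/2$ we then have $Z_+\geq Z_-$, $Z_+\geq w\cos(\phi/2)$ and $Z_+^2-Z_-^2=4abXY\cos\phi$. Therefore
$$
-\partial_\phi h=\frac p2\,abXY\sin\phi\,(Z_+^{p-2}-Z_-^{p-2})\geq p\,a^2b^2X^2Y^2Z_+^{p-4}\sin2\phi .
$$
It follows that $h(\theta,0)-h(\theta,\phi)\geq p\,a^2b^2w(\theta)^p\psi(\phi)$ for all $\theta$ and $\phi$. Here $\psi$ is the even $\pi$-periodic function given on $[0,\pi/2]$ by
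$$
\psi(\phi)=\int_0^\phi\cos^{p-4}\frac t2\,\sin2t\dd t\geq\cos^{p-4}\frac\phi2\,\sin^2\phi\geq\phi^2\cos^p\frac\phi2 .
$$
Put $\Lambda=n_0^2+23/4$, so that $1.93/\sqrt\Lambda<\pi/9$. Lemma \ref{lem:waves} gives
$$
\int_0^{\pi/9}w^p\,\psi(k\theta)\dd\theta\geq9\int_0^{\pi/9}\theta^2\Bigl(w\cos\frac{3\theta}2\Bigr)^p\dd\theta
\geq9\int_0^{1.93/\sqrt\Lambda}\theta^2\Bigl(1-\frac{\Lambda\theta^2}6\Bigr)^p\dd\theta .
$$
The bound of Lemma \ref{lem:point} applies to $h(\theta,0)$, so this gain may be subtracted from \eqref{eq:rec}. By Lemma \ref{lem:beta} and $\Lambda\leq1.23n_0^2$,
$$
\eps_p(A)\leq R-9\cdot1.94\,N^3a^2b^2\Lambda^{-3/2}\leq R-12.7\,\frac{b^2}a .
$$
For $\Delta=0,1,2$, the quantity $12.7\,b^2/a$ is at least $6.3$, $4.5$, $3.1$ respectively. By \eqref{eq:table}, $\eps_p(A)<-3/2$.
\end{proof}

\section{The $L^p$ theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
The inequality $c_pN^{p-1}\leq\|P_{[N]}\|_p^p$ is part of Lemma \ref{lem:ap}. We prove the other assertions by induction on $N$, for all $p\geq4$ simultaneously. Corollary \ref{cor:small} covers $N\leq8$.

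Let $N\geq9$, and split $A$ as in Section 4. We must show that $\eps_p(A)\leq-3/2$. By the induction hypothesis and Lemma \ref{lem:ap}, $\eps_q(A_j)\leq5/8$ for all $q\geq4$ as soon as $n_j\geq2$.

\smallskip\noindent\emph{Case 1: $\Delta\leq3$.} If $A_0$ and $A_1$ are progressions, we apply Proposition \ref{pro:two}. If one of them is not a progression and has at least four elements, its excess is at most $-3/2$. Since $W_1\geq W_0$, \eqref{eq:rec} and \eqref{eq:table} then give
$$
\eps_p(A)\leq R-\tfrac{17}8W_0<-\tfrac32 .
$$
In the remaining situation, $(n_0,n_1)=(6,3)$ and $\eps_p(A_1)<0$. Then $W_1\geq3$, and $\eps_p(A)\leq R-\frac58W_1<-2$.

\smallskip\noindent\emph{Case 2: $\Delta\geq4$ and $n_1\geq2$.} By \eqref{eq:rec}, it suffices to show that $G\geq\frac58W+\frac32$. If $s\geq7/8$, then $G\geq12s^2/(1+s)\geq4.9$ and $W\leq5.24$, which is enough. If $s\leq7/8$, we use $n_0n_1\geq2(N-2)$ and $N\geq9$:
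$$
sG=\frac{6(n_0n_1)^{3/2}}N(1-s)\geq\frac{6\cdot14^{3/2}}{9\cdot8}>4.36 .
$$
On the other hand, $s(\frac58W+\frac32)=\frac18(30+17s-15s^2)<4.36$ for every $s$.

\smallskip\noindent\emph{Case 3: $n_1=1$.} Here $b=1/N$. Let $X=|P_{A_0}(z^2)|/n_0\in[0,1]$. By convexity, $I_p(A)$ is at most $N$ times the mean of
$$
h=\tfrac12\bigl((aX+b)^p+|aX-b|^p\bigr).
$$

Assume first that $p\leq N$. The mean of $X^{p/2}$ is at most that of $X^2$, which is $1/n_0$. So Lemma \ref{lem:point} gives
$$
I_p(A)\leq a^3I_p(A_0)+b^3+6ab^2\leq c_p\bigl(1-3b+3b^2+\tfrac58b^2\bigr)+6b^2 .
$$
By \eqref{eq:cp}, $\eps_p(A)\leq-3N+3.625+4.55\sqrt N<-3/2$.

Assume next that $p>N$. If $X<b/a$, then $h\leq(2/N)^p$. If $X\geq b/a$, then $0\leq aX-b\leq(1-2/N)X$. Moreover $aX+b\leq\sqrt X$, because
$$
aX+b-\sqrt X=(\sqrt X-1)(a\sqrt X-b).
$$
In both cases $h\leq\frac12(X^{p/2}+e^{-2}X^p)+(2/N)^p$, and therefore
$$
I_p(A)\leq\frac1{2a}\bigl(I_{p/2}(A_0)+e^{-2}I_p(A_0)\bigr)+N(2/N)^p .
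$$
Since $p/2>4$ and $n_0\geq8$, we have $I_q(A_0)\leq1.01c_q$ for $q=p/2$ and $q=p$. By \eqref{eq:cp}, $c_{p/2}\leq1.5c_p$ and $N(2/N)^p\leq0.001c_p$. Hence
$$
\frac{I_p(A)}{c_p}\leq\frac9{16}\cdot1.01\,(1.5+e^{-2})+0.001<0.94<1-\frac3{2N^2}.
$$
This completes the induction.
\end{proof}

\section{An application to Christ's problem on the line}

\begin{proof}[Proof of Theorem \ref{th:line}]
For finite $A\subset\Z$ and for $E\subset\R$, put
$$
\nu(A)=\bigl(\|P_A\|_p^p/c_p\bigr)^{1/(p-1)},\qquad\mu(E)=\bigl(\|\widehat{\chi_E}\|_p^p/c_p\bigr)^{1/(p-1)}.
$$
Then $\mu(\lambda E)=\lambda\mu(E)$ for $\lambda>0$, and we have to prove that $\mu(E)\leq|E|$. By Theorem \ref{th:main} and Lemma \ref{lem:ap}, there is a constant $C=C(p)$ such that
\begin{equation}\label{eq:nu}
\nu(A)\leq n+\frac Cn\qquad\text{and}\qquad\nu(A)\leq n-\frac3{2(p-1)n}.
\end{equation}
The first bound holds for every set of $n\geq1$ elements. The second holds if $n\geq4$ and $A$ is not a progression.

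The sets $E_x=\{n\in\Z:x+n\in E\}$, $0\leq x<1$, have mean cardinality $|E|$. For $k\in\Z$,
$$
\widehat{\chi_E}(\theta+k)=\int_0^1e^{-2i\pi x(\theta+k)}P_{E_x}(e^{-2i\pi\theta})\dd x .
$$
We apply the Hausdorff--Young inequality for Fourier series to the sum over $k$, and then Minkowski's inequality to the integral over $\theta\in[0,1]$. This standard factorization gives
\begin{equation}\label{eq:fold}
\mu(E)\leq\int_0^1\nu(E_x)\dd x .
\end{equation}
Thus $\mu(E)\leq|E|+C$. Applying this to $\lambda E$ and letting $\lambda\to\infty$ proves the inequality.

Suppose now that $\mu(E)=|E|=1$. We first show that $E$ contains an interval. Let $K$ be the inverse Fourier transform of the integrable function $|\widehat{\chi_E}|^{p-2}\widehat{\chi_E}$. It is real and continuous, and $\int_EK=c_p$. If $S$ has finite measure and is disjoint from $E$, convexity and the inequality just proved give
$$
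c_p+p\int_SK\leq\|\widehat{\chi_{E\cup S}}\|_p^p\leq c_p(1+|S|)^{p-1}.
$$
Taking $S$ small, we see that $K\leq(1-1/p)c_p$ almost everywhere outside $E$. The open set $\{K>(1-1/p)c_p\}$ is nonempty, and it is contained in $E$ up to a null set.

Consequently there is $c>0$ such that, for large $\lambda$, almost every $(\lambda E)_x$ contains at least $c\lambda$ consecutive integers. Such a set is a progression only if it is a block of consecutive integers.

If $E$ is not an interval up to a null set, there are sets $S_1<S_2<S_3$ of positive measure with $S_1,S_3\subset E$ and $S_2\cap E=\emptyset$. By Lebesgue's density theorem, $x+\Z$ meets all three sets $\lambda S_j$, except for $x$ in a subset of $[0,1)$ whose measure is $o(1)$ as $\lambda\to\infty$. Outside this subset, $(\lambda E)_x$ is not a progression. Moreover, $(\lambda E)_x$ has at most $2\lambda$ elements for at least half of the $x$. By \eqref{eq:nu} and \eqref{eq:fold},
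$$
\lambda=\mu(\lambda E)\leq\lambda+o(1)\frac C{c\lambda}-\Bigl(\frac12-o(1)\Bigr)\frac3{4(p-1)\lambda},
$$
which is impossible for large $\lambda$.
\end{proof}

The layer cake representation, followed by the inequalities of Minkowski and H\"older, extends this to functions.

\begin{coro}
Let $p\geq4$ and let $\ffi\geq0$ be bounded and integrable on $\R$. Then
$$
\|\widehat\ffi\|_p\leq c_p^{1/p}\int_0^\infty|\{\ffi>t\}|^{1-1/p}\dd t\leq\bigl(c_p\|\ffi\|_\infty\|\ffi\|_1^{p-1}\bigr)^{1/p},
$$
with equality when $\ffi$ is the characteristic function of an interval.
\end{coro}

\section{Concluding remarks}

We have not settled the range $2<p<4$, either on $\Z$ or on $\R$, and the proof does not extend to all of it by a mere change of constants. The induction uses that progressions have bounded excess, which is no longer true for $p\leq3$.

Near $p=2$, even the separation of progressions from other sets by $c_p$ fails. As $k\to\infty$, $I_p(\{0,1,k,k+1\})$ tends to $I_p([2])^2$. Both $I_p([2])^2$ and $c_p$ equal $1$ at $p=2$. Their derivatives there are $1-2\log2=-0.386\dots$ and $\gamma-1=-0.422\dots$, where $\gamma$ is Euler's constant. So these sets have positive excess when $p$ is slightly larger than $2$ and $k$ is large. This does not contradict the maximality of progressions, but a proof in that range would need a different induction hypothesis.

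\end{document}
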